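# Out(Wₙ) is a CAT(0) group only for n ≤ 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W_n$ be the free product of $n$ groups of order two. We prove that $\mathrm{Out}(W_n)$, $\mathrm{Aut}(W_n)$ and their pure subgroups are CAT(0) groups if and only if $n\le3$. The Dehn function of $\mathrm{Out}(W_n)$ is quadratic for $n=4$ and exponential for $n\ge5$. The method used for $n=4$ also shows that the mapping class group of the five-punctured sphere, which is virtually CAT(0), is not CAT(0).

## 1. Introduction

An action is *geometric* if it is proper, cocompact and isometric. A group is *CAT(0)* if it acts geometrically on a CAT(0) space; such a space is necessarily proper. Let $\mathrm{Aut}^0(W_n)$ be the finite-index subgroup of $\mathrm{Aut}(W_n)$ sending each standard generator to a conjugate of itself. Let $\mathrm{Out}^0(W_n)$ be its image in $\mathrm{Out}(W_n)$.

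### Previous results

Piggott, Ruane and Walsh [PRW] proved that $\mathrm{Aut}(W_3)\cong\mathrm{Aut}(F_2)$ is CAT(0). For $n\ge4$, Cunningham [Cu] proved that McCullough–Miller space has no $\mathrm{Out}^0(W_n)$-equivariant piecewise Euclidean CAT(0) metric, and no such piecewise hyperbolic CAT(−1) metric. Lyman [L2] determined, for all free products, when the spine of Outer space has an equivariant piecewise Euclidean or hyperbolic CAT(0) metric.

These negative results exclude particular spaces. Whether the groups themselves are CAT(0) is asked in [Cu] and [L1], and to my knowledge has remained open.

### New results

**Theorem A.** Each of $\mathrm{Out}(W_n)$, $\mathrm{Out}^0(W_n)$, $\mathrm{Aut}(W_n)$ and $\mathrm{Aut}^0(W_n)$ is CAT(0) if and only if $n\le3$.

This implies Cunningham's theorem, since a metric of the kind he excludes would give a geometric action.

**Theorem B.** The Dehn function of $\mathrm{Out}(W_4)$ is quadratic. The Dehn functions of $\mathrm{Out}(W_n)$ for $n\ge5$, and of $\mathrm{Aut}(W_n)$ for $n\ge4$, are exponential.

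In the exponential cases, therefore, the groups are not even quasi-isometric to CAT(0) groups or automatic groups. These cases follow from a general statement. A *partial conjugation* of a free product conjugates one factor by an element of another and fixes the remaining factors.

**Theorem C.** Let $G=A_1*\dots*A_n$, with each $A_i$ nontrivial and finitely generated.

1. Let $\Gamma$ be a finitely presented subgroup of $\mathrm{Out}(G)$ with $n\ge5$, or of $\mathrm{Aut}(G)$ with $n\ge4$. Suppose $\Gamma$ permutes the conjugacy classes of the $A_i$ and contains all partial conjugations and, in the second case, all inner automorphisms. Then its Dehn function is at least exponential.
2. If all $A_i$ are finite, the Dehn functions of $\mathrm{Out}(G)$ and $\mathrm{Aut}(G)$ are at most exponential.

Part 1 also applies to the pure symmetric automorphism group of $F_n$ for $n\ge4$.

**Theorem D.** The mapping class group $\mathrm{Mod}(S_{0,5})$, in which punctures may be permuted, is not CAT(0). It has a CAT(0) subgroup of index five.

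The second sentence is known. Together the two give a negative answer to the question, recorded as open in [AHV], of whether every virtually CAT(0) group is CAT(0). I do not decide whether some smaller finite-index subgroup of $\mathrm{Out}^0(W_4)$ is CAT(0).

### A related claim

The preprint [GK] asserts that the palindromic automorphism group $\Pi A(F_m)$ has exponential Dehn function for $m\ge3$. Its argument infers exponential area for certain words from a theorem of [BV1] that concerns different words, so it does not establish the assertion.

The group $\Pi A(F_m)$ is the stabilizer of a standard generator in $\mathrm{Aut}(W_{m+1})$. It maps to $\mathrm{Out}(W_{m+1})$ with finite kernel and finite-index image. Theorem B therefore proves the assertion for $m\ge4$ and disproves it for $m=3$.

### Credit for methods

Translation-length obstructions for automorphism groups go back to Gersten [Ge]. Crisp and Paoluzzi [CP] made related calculations for the braid group $B_4$. Angle-sum obstructions appear in work of Crisp [Cr] and, combined with characters of centralizers, in OpenAI's construction of an Artin group that is not CAT(0) [OA].

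Section 5 adapts the commutator loops of Bridson and Vogtmann [BV1] and the restriction to minimal subtrees used in [HM, BV2]. Section 6 uses Stallings folds. The analogous upper bound for free groups is due to Hatcher and Vogtmann [HV].

## 2. An angle inequality

Let $\Gamma$ act geometrically on a CAT(0) space $X$, and write $|g|$ for translation length. We use the following standard facts [BH, II.6.8, II.6.10, II.7.1].

If $g$ has infinite order, then $|g|>0$ and the union of its axes splits as $Y\times\mathbb R$, with $g$ translating the second factor by $|g|$. Every $h$ commuting with $g$ preserves this splitting and translates the second factor by some amount $\tau_g(h)$. Put $B(g,h)=|g|\,\tau_g(h)$. This number is invariant under simultaneous conjugation, and:

- **(P1)** The map $h\mapsto B(g,h)$ is a homomorphism from the centralizer of $g$ to $\mathbb R$. In particular it vanishes on torsion elements of the centralizer.
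- **(P2)** A subgroup $A\cong\mathbb Z^2$ acts as a lattice of translations on a flat plane in $X$. For nontrivial $g,h\in A$, the number $B(g,h)$ is the inner product of their translation vectors.

We write $\angle(g,h)$ for the angle between these vectors. A *3-flat* is an isometrically embedded copy of Euclidean 3-space.

**Lemma 2.1.** If a finite-index subgroup of $\Gamma$ acts properly and cocompactly on a contractible simplicial 2-complex $K$, then $X$ contains no 3-flat.

*Proof.* The complex $K$ is uniformly contractible and quasi-isometric to $X$. Suppose $E\subset X$ is a 3-flat, and tile it by unit cubes. Extending over skeleta gives a cellular map $f:E\to K$ at bounded distance from the quasi-isometry.

On the vertices of $K$, compose a quasi-inverse with nearest-point projection to $E$, and extend affinely. This gives a map $g:K\to E$ such that images of simplices are uniformly bounded and $gf$ is at bounded distance from the identity.

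Let $Q$ be a large cube centred at $0$. Since $K$ has no 3-cells, the cellular chain $f_\#(\partial Q)=\partial f_\#(Q)$ is zero. So $f|_{\partial Q}$ is null-homologous in the smallest subcomplex $K'$ containing its image. For large $Q$, the set $g(K')$ misses $0$, and $gf|_{\partial Q}$ is homotopic to the inclusion in $E\setminus\{0\}$. This is a contradiction. ∎

**Lemma 2.2.** Suppose $X$ contains no 3-flat. Let $g_1,\dots,g_m\in\Gamma$, with indices modulo $m$. Suppose each $H_i=\langle g_i,g_{i+1}\rangle$ is isomorphic to $\mathbb Z^2$, and $H_m\cap H_i$ is cyclic (possibly trivial) for $i\ne m$. Then
$$\sum_{i=1}^m\angle(g_i,g_{i+1})\ge2\pi .$$

*Proof.* We use two theorems of Kleiner [K, Theorems A and C]. First, the geometric dimension of a CAT(1) space is the supremum of the topological dimensions of its compact subsets. Second, for a proper cocompact CAT(0) space, the geometric dimension of the Tits boundary is one less than the largest dimension of a flat. Hence compact subsets of the CAT(1) space $\partial_TX$ have dimension at most one.

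Let $F_i$ be a flat plane for $H_i$, and let $\xi_i$ be the attracting endpoint of the axes of $g_i$. The circle $\partial F_i$ contains an arc $I_i$ from $\xi_i$ to $\xi_{i+1}$ of length $\angle(g_i,g_{i+1})\in(0,\pi)$. These arcs form a loop, with image $\Lambda$.

We claim that $\partial F_m\cap\partial F_i$ is finite for $i\ne m$. Let $\xi$ lie in this intersection and fix $x\in F_m$. There are $a_k\in H_m$ and $b_k\in H_i$ with $a_kx\to\xi$ and $d(a_kx,b_kx)$ bounded. By properness, we may pass to a subsequence on which $b_k^{-1}a_k$ is constant. Then $a_ka_1^{-1}=b_kb_1^{-1}\in H_m\cap H_i$, and $a_ka_1^{-1}x\to\xi$. A cyclic group of translations has at most two limit points, which proves the claim.

Consequently some open subarc $J\subset I_m$ misses all the other arcs. Collapsing $\Lambda\setminus J$ gives a map $\Lambda\to S^1$ under which our loop has degree $\pm1$.

If the loop has length less than $2\pi$, it lies in the open ball of radius $\pi$ about $\xi_1$, so it contracts along geodesics [BH, II.1.4]. The image $D$ of this contraction is compact, and so has dimension at most one. Every map from a closed subset of such a space to $S^1$ extends over the space [HW, Chapter VI]. Extending $\Lambda\to S^1$ over $D$ shows that the degree is zero, a contradiction. ∎

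## 3. The obstruction in rank four

Let $W_3=\langle a,b,c\rangle$. We compose automorphisms as functions and write $\iota_w(v)=wvw^{-1}$. An automorphism fixing $w$ commutes with $\iota_w$.

For each ordering $(x,y,z)$ of $a,b,c$, define two elements of $\mathrm{Aut}^0(W_3)$:

- $C_{xy}$ fixes $x,y$ and sends $z$ to $(xy)^{-1}z(xy)$.
- $S_{xy}=\iota_{xy}C_{xy}$ conjugates $x,y$ by $xy$ and fixes $z$.

Interchanging $x$ and $y$ inverts $\iota_{xy}$, $C_{xy}$ and $S_{xy}$.

For $k\ge0$, the element $C_{xy}^k(xz)$ is conjugate to the cyclically reduced word $(xy)^{2k}xz$. Thus $C_{xy}$ and $S_{xy}$ have infinite order in $\mathrm{Out}(W_3)$. Either of them, together with an infinite-order inner automorphism commuting with it, therefore generates $\mathbb Z^2$.

**Proposition 3.1.** Suppose a group containing $\mathrm{Aut}^0(W_3)$ acts geometrically on a CAT(0) space with no 3-flat. Then $|\iota_{ab}|>|C_{ab}|$.

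*Proof.* Put $p_{xy}=|\iota_{xy}|$, and define $\psi_{xy}\in(0,\pi/2)$ by
$$\tan\psi_{xy}=p_{xy}/|C_{xy}|.$$
These numbers depend only on the unordered pair $\{x,y\}$. We will show that all three angles $\psi_{xy}$ exceed $\pi/4$.

Put $r=|\iota_{abc}|$. Every $xyz$ is conjugate to $(abc)^{\pm1}$, so $|\iota_{xyz}|=r$ for every ordering.

*Step 1: angles.* The involutions $\iota_x,\iota_y$ commute with $C_{xy}$. By (P1), $B(C_{xy},\iota_{xy})=0$. By (P2),
$$|S_{xy}|=\frac{p_{xy}}{\sin\psi_{xy}},\qquad B(S_{xy},\iota_{xy})=p_{xy}^2,\qquad \angle(S_{xy},\iota_{xy}^{-1}C_{xy})=2\psi_{xy}. \tag{1}$$
The involution $\iota_z$ commutes with $S_{xy}$, so (P1) gives
$$B(S_{xy},\iota_{xyz})=B(S_{xy},\iota_{zxy})=p_{xy}^2. \tag{2}$$
Hence there is $\varepsilon_{xy}=\varepsilon_{yx}\in(0,\pi/2)$ with
$$\angle(S_{xy},\iota_{xyz})=\angle(S_{xy},\iota_{zxy})=\frac\pi2-\varepsilon_{xy},\qquad \sin\varepsilon_{xy}=\frac{p_{xy}}r\sin\psi_{xy}. \tag{3}$$

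*Step 2: a lantern relation.* Let $\kappa$ be the involution that fixes $a,c$ and sends $b$ to $cbc$. Put $R=\kappa S_{ac}\kappa$. Then
$$\iota_{abc}=S_{ab}S_{bc}R.$$
Indeed, $R^{-1}$ sends the generating triple $(a,c,cbc)$ to $(cac,cacac,cbc)$. Both $\iota_{abc}R^{-1}$ and $S_{ab}S_{bc}$ send $(a,c,cbc)$ to $(ababa,abacaba,aba)$.

Since $\kappa(acb)=abc$, the pair $(R,\iota_{abc})$ is conjugate to $(S_{ac},\iota_{acb})$. In particular all three factors commute with $\iota_{abc}$. Applying $B(\iota_{abc},\cdot)$, and using (2) and the symmetry in (P2), gives $r^2=p_{ab}^2+p_{bc}^2+p_{ac}^2$. Number the three unordered pairs $1,2,3$. By (3),
$$\sum_{i=1}^3\frac{\sin^2\varepsilon_i}{\sin^2\psi_i}=1. \tag{4}$$

*Step 3: pentagons.* For any ordering $(x,y,z)$, consider
$$g_1=S_{xy},\quad g_2=\iota_{xyz},\quad g_3=S_{yz},\quad g_4=\iota_{yzx},\quad g_5=\iota_yS_{xy}\iota_y=\iota_{xy}^{-1}C_{xy}.$$
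The pair $(g_4,g_5)$ is conjugate by $\iota_y$ to $(\iota_{zxy},S_{xy})$. So every cyclically consecutive pair generates $\mathbb Z^2$.

The inner automorphisms in $\langle g_5,g_1\rangle$ are powers of $\iota_{xy}$, so this group contains no nontrivial power of $g_2$ or $g_4$. Each of the other four consecutive pairs contains $g_2$ or $g_4$. Thus Lemma 2.2 applies, and (1) and (3) give
$$2\left(\tfrac\pi2-\varepsilon_{xy}\right)+2\left(\tfrac\pi2-\varepsilon_{yz}\right)+2\psi_{xy}\ge2\pi.$$
As the ordering varies, this says
$$\varepsilon_i+\varepsilon_j\le\psi_i\qquad\text{for all }i\ne j. \tag{5}$$

*Step 4: trigonometry.* Renumber so that $\varepsilon_1\ge\varepsilon_2\ge\varepsilon_3>0$. Suppose some $\psi_i\le\pi/4$. By (5), $\varepsilon_1+\varepsilon_3\le\pi/4$.

The function $f(t)=\sin t/\sin(\varepsilon_1+t)$ is positive and increasing on $(0,\varepsilon_1]$. We use the identity
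$$\sin^2(s+t)=\sin^2s+\sin^2t+2\sin s\sin t\cos(s+t).$$
Together with (4) and (5), it gives
$$1\le\frac{\sin^2\varepsilon_1+\sin^2\varepsilon_2}{\sin^2(\varepsilon_1+\varepsilon_2)}+f(\varepsilon_3)^2
=1-2\sin\varepsilon_1\cot(\varepsilon_1+\varepsilon_2)f(\varepsilon_2)+f(\varepsilon_3)^2.$$
Since $f(\varepsilon_2)\ge f(\varepsilon_3)$ and $\varepsilon_1+\varepsilon_2\le2\varepsilon_1<\pi/2$, we get $f(\varepsilon_3)\ge2\sin\varepsilon_1\cot2\varepsilon_1$. Equivalently,
$$f(\varepsilon_3)\cos\varepsilon_1\ge\cos2\varepsilon_1. \tag{6}$$
The left side is at most $f(\varepsilon_1)\cos\varepsilon_1=1/2$, so $\varepsilon_1\ge\pi/6$. Then $\sin(\varepsilon_1+\varepsilon_3)>1/2$, and
$$f(\varepsilon_3)\cos\varepsilon_1<2\sin\varepsilon_3\cos\varepsilon_1\le\sin2\varepsilon_3\le\cos2\varepsilon_1.$$
The last step uses $2\varepsilon_3\le\pi/2-2\varepsilon_1$. This contradicts (6). ∎

**Theorem 3.2.** No group containing $\mathrm{Out}^0(W_4)$ with finite index is CAT(0).

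*Proof.* Suppose such a group acts geometrically on a CAT(0) space $X$. The group $\mathrm{Out}^0(W_4)$ acts properly and cocompactly on McCullough–Miller space, a contractible 2-complex [MM]. By Lemma 2.1, $X$ has no 3-flat.

Write $W_4=\langle a,b,c,d\rangle$. Let $\gamma$ be the outer class of $c\mapsto(ab)^{-1}c(ab)$, and let $\delta$ be that of $d\mapsto(ab)^{-1}d(ab)$. In each case the other generators are fixed.

Extending automorphisms by $d\mapsto d$ embeds $\mathrm{Aut}^0(\langle a,b,c\rangle)$ in $\mathrm{Out}^0(W_4)$. Indeed, an element that normalizes $\langle a,b,c\rangle$ and centralizes $d$ is trivial. This embedding sends $C_{ab}$ to $\gamma$ and $\iota_{ab}$ to $\delta$, so Proposition 3.1 gives $|\delta|>|\gamma|$. Interchanging the roles of $c$ and $d$ gives $|\gamma|>|\delta|$, a contradiction. ∎

**Proof of Theorem D.** The stabilizer of a puncture has index five and is isomorphic to $B_4/Z(B_4)$. This group acts geometrically on a CAT(0) 2-complex [Br, PRW]. So if $\mathrm{Mod}(S_{0,5})$ acts geometrically on a CAT(0) space, that space has no 3-flat.

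We use standard facts about Dehn twists [FM]. All twists $T_\gamma$ about essential simple closed curves are conjugate, so they have a common translation length $\ell>0$. Ordered pairs of distinct disjoint curves form a single orbit, so the corresponding twists make a common angle $\theta$.

Each curve $\gamma$ bounds a disc with three punctures. The lantern relation in this disc reads $T_\gamma=T_xT_yT_z$, with $x,y,z$ essential and disjoint from $\gamma$. By (P1), $\ell^2=3\ell^2\cos\theta$. Thus $\cos\theta=1/3>\cos(2\pi/5)$, and $5\theta<2\pi$.

Place the punctures $1,\dots,5$ in order on the equator, and take the curves surrounding the arcs $12,34,51,23,45$. Cyclically consecutive curves are disjoint, so their twists generate $\mathbb Z^2$. A multitwist determines its curves, so these five subgroups have pairwise cyclic intersections. Lemma 2.2 gives $5\theta\ge2\pi$, a contradiction. ∎

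## 4. The Dehn function of Out(W₄)

Let $x_{ij}$ be the outer class that conjugates the $j$th generator by the $i$th. Mühlherr's presentation ([Mü]; see [Cu, §5]) says that $\mathrm{Out}^0(W_4)$ has generators $x_{ij}$ and defining relations
$$x_{ij}^2=1,\qquad x_{ij}x_{ik}x_{il}=1,\qquad [x_{ij},x_{kl}]=1\qquad(\{i,j,k,l\}=\{1,2,3,4\}).$$
So $U_i=\{1,x_{ij},x_{ik},x_{il}\}$ is a Klein four-group, and the abelianization is $U_1\times\dots\times U_4$.

Let $V=\{1,v_2,v_3,v_4\}$ be the normal Klein four-group of permutations of the generators, where $v_k(1)=k$. The group $H=\mathrm{Out}^0(W_4)\rtimes V$ has index six in $\mathrm{Out}(W_4)$.

Put $U=U_1$ and $u_j=x_{1j}$. Since $V$ permutes the $U_i$ simply transitively, $(U_1*\dots*U_4)\rtimes V=U*V$. Also $v_ku_jv_k=x_{kl}$ when $\{j,k,l\}=\{2,3,4\}$. Hence
$$H=(U*V)\big/\langle\!\langle (u_jv_k)^4:\ j\ne k\rangle\!\rangle. \tag{7}$$
For $j\ne k$, the group $D_{jk}=\langle u_j,v_k\rangle=\langle x_{1j},x_{kl}\rangle\rtimes\langle v_k\rangle$ is dihedral of order eight. It meets $U$ in $\langle u_j\rangle$ and $V$ in $\langle v_k\rangle$, as the abelianization above shows.

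Form the bipartite graph with one edge for each $h\in H$, joining the vertices $hU$ and $hV$. Each coset $hD_{jk}$ is the edge set of an embedded 8-cycle. Attach an octagon, *of type $(j,k)$*, along each such cycle.

The resulting complex $Y$ is simply connected. Indeed, its 1-skeleton is the quotient of the Bass–Serre tree of $U*V$ by the freely acting normal subgroup in (7), and the octagons kill the conjugates of the relators. The group $H$ acts properly and cocompactly on $Y$. Each edge lies in exactly one octagon of each type.

Let $\Delta$ be a minimal-area van Kampen diagram for an embedded loop of length $L$ in $Y$. It is a disc. Faces sharing an edge have different types, since otherwise they would cancel.

At a $U$-vertex, the two edges of an octagon of type $(j,k)$ have the form $h$ and $hu_j$. So around an interior $U$-vertex of $\Delta$, the corresponding elements $u_j$ multiply to $1$. Such a vertex therefore has degree at least two. In degree two, its faces have the same first index. In degree three, all three first indices occur. The same statements hold at $V$-vertices for second indices.

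Call an interior vertex of degree two *removable*. We need two observations.

1. *No two removable vertices are adjacent.* Otherwise the faces along the edge joining them would have the same type.
2. *At an interior vertex of degree three, at most one edge leads to a removable vertex.* Suppose it is a $U$-vertex and two edges do. Then all three faces have the same second index $k$. One of them has first index $k$, which is impossible. The case of a $V$-vertex is symmetric.

Erase the removable vertices. By observation 1, each resulting edge consists of $w\in\{1,2\}$ original edges; call $w$ its *weight*. Realize each face as a Euclidean polygon inscribed in a unit circle, with a side of weight $w$ subtending the angle $w\pi/4$. These polygons glue isometrically. Each has area at least $2$, and its angle between sides of weights $w,w'$ is $\pi-(w+w')\pi/8$.

At an interior vertex with incident weights $w_1,\dots,w_m$, the total angle is
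$$m\pi-\frac\pi4(w_1+\dots+w_m).$$
For $m\ge4$ this is at least $m\pi/2\ge2\pi$. For $m=3$ the weights sum to at most $4$ by observation 2, so the angle is again at least $2\pi$.

Thus $\Delta$ is a CAT(0) disc of perimeter at most $L$. By Reshetnyak's majorization theorem [Re], it is a 1-Lipschitz image of a convex plane region of the same perimeter, so its area is at most $L^2/4\pi$. Hence it has at most $L^2/8\pi$ faces.

Every edge loop decomposes into embedded loops and backtracks, so $H$ satisfies a quadratic isoperimetric inequality. Since $H$ contains $\mathbb Z^2$, it is not hyperbolic, and so its Dehn function is at least quadratic [BH, III.H.2]. We have proved:

**Theorem 4.1.** The Dehn function of $\mathrm{Out}(W_4)$ is quadratic.

## 5. The exponential lower bound

### Trees

Let $G=A_1*\dots*A_n$. By a *$G$-tree* we mean a simplicial tree with a cocompact $G$-action without inversions, with trivial edge stabilizers, whose nontrivial vertex stabilizers are exactly the conjugates of the $A_i$.

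The *core* of a $G$-tree $T$ is the convex hull of the vertices with nontrivial stabilizer. Let $[T]$ be the core with all valence-two vertices of trivial stabilizer erased, taken up to equivariant isomorphism. Such an isomorphism is unique when it exists, because it is determined on the vertices with nontrivial stabilizer.

The classes $[T]$ are the vertices of the *spine* $K(G)$. Its simplices are the chains of equivariant edge collapses. The spine is contractible [GL1, GL2]. For $n=3$ the quotient graphs have two or three edges, so $K(G)$ is a tree.

An automorphism $\Phi$ permuting the conjugacy classes of the factors acts on $K(G)$: in $\Phi T$, the element $g$ acts as $\Phi^{-1}(g)$ does in $T$. Inner automorphisms act trivially. If the factors are finite, $K(G)$ is locally finite and $\mathrm{Out}(G)$ acts properly and cocompactly.

Now let $n\ge5$ and $P=A_1*A_2*A_3$. For a vertex $T$ of $K(G)$, let $T_P$ be the convex hull of the vertices with nontrivial stabilizer in $P$, and put $\rho(T)=[T_P]\in K(P)$. For $j=4,5$, let $x_j(T)\in T_P$ be the point nearest to the vertex fixed by $A_j$. We regard it as a point of the tree $\rho(T)$, whose edges have length one, by spacing erased vertices evenly.

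**Lemma 5.1.** The map $\rho:K(G)\to K(P)$ is simplicial. If $T,T'$ are adjacent and $\rho(T)=\rho(T')=S$, then $d_S(x_j(T),x_j(T'))\le1$.

*Proof.* A collapse $T\to T'$ maps each segment onto the segment between the images of its endpoints. It therefore restricts to a collapse $T_P\to T'_P$, so $\rho$ is simplicial.

The point $x_j(T)$ is the unique point of $T_P$ lying on every segment from the $A_j$-vertex to $T_P$. Hence the collapse sends $x_j(T)$ to $x_j(T')$.

If $\rho(T)=\rho(T')=S$, counting edge orbits shows that no edge of $S$ is entirely collapsed. By uniqueness of equivariant isomorphisms, the induced map sends each closed edge of $S$ to itself. ∎

For $w\in P$, let $\alpha_w$ act by $x\mapsto w^{-1}xw$ on $A_4$ and trivially on the other factors. Define $\beta_w$ in the same way using $A_5$. These are products of partial conjugations, and every $\alpha_w$ commutes with every $\beta_{w'}$. From the definitions, $\rho(\alpha_w\beta_{w'}T)=\rho(T)$ and
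$$x_4(\alpha_w\beta_{w'}T)=w\,x_4(T),\qquad x_5(\alpha_w\beta_{w'}T)=w'x_5(T). \tag{8}$$

**Lemma 5.2.** There are $u\in P$ and a product $\varphi$ of partial conjugations of $P$ such that, in every $P$-tree, the translation lengths of both $\varphi^k(u)$ and $\varphi^{-k}(u)$ grow exponentially as $k\to\infty$. Moreover, $\varphi$ acts hyperbolically on the tree $K(P)$.

*Proof.* Choose $1\ne g_i\in A_i$ for $i=1,2,3$. Define $g_m$ for all $m\in\mathbb Z$ by
$$g_{m+3}=g_{m+2}\,g_m\,g_{m+2}^{-1}.$$
Let $\chi_1,\chi_2,\chi_3$ apply $\iota_{g_3}$ to $A_1$, $\iota_{g_1}$ to $A_2$ and $\iota_{g_2}$ to $A_3$, respectively. Then $\varphi=\chi_1\chi_2\chi_3$ satisfies $\varphi(g_m)=g_{m+3}$ for $m=1,2,3$, and hence for all $m$. Put $u=g_1g_2$.

In a $P$-tree, let $y_m$ be the unique fixed point of $g_m$, and put $d_m=d(y_m,y_{m+1})$. The translation length of $g_mg_{m+1}$ is $2d_m$. Also $y_{m+3}=g_{m+2}y_m$, and $g_{m+2}$ moves every direction at $y_{m+2}$.

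Choose a tree in which $y_2$ lies strictly between $y_1$ and $y_3$. Induction shows that, for $m\ge1$, the point $y_{m+1}$ lies strictly between $y_m$ and $y_{m+2}$, and $d_{m+2}=d_m+d_{m+1}$.

Next choose a tree in which $y_3$ lies strictly between $y_1$ and $y_2$. Downward induction shows that, for $m\le0$, the point $y_{m+2}$ lies strictly between $y_m$ and $y_{m+1}$, and $d_m=d_{m+1}+d_{m+2}$.

Both recurrences give exponential growth. Any two $P$-trees admit equivariant Lipschitz maps in both directions, so both growth statements hold in every $P$-tree. In particular no nonzero power of $\varphi$ fixes a vertex of $K(P)$, so $\varphi$ is hyperbolic. ∎

### Proof of Theorem C(1)

Extend $\varphi$ by the identity on the other factors, and put $\alpha=\alpha_u$ and $\beta=\beta_u$. We prove the lower bound for any finitely presented $\Gamma\le\mathrm{Out}(G)$ that permutes the conjugacy classes of the factors and contains $\varphi,\alpha,\beta$. Include these three among its generators.

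For $k>0$, write $u_\pm=\varphi^{\pm k}(u)$. The elements $\varphi^k\alpha\varphi^{-k}=\alpha_{u_+}$ and $\varphi^{-k}\beta\varphi^k=\beta_{u_-}$ commute. So the word
$$w_k=\varphi^k\alpha\,\varphi^{-2k}\beta\,\varphi^{2k}\alpha^{-1}\varphi^{-2k}\beta^{-1}\varphi^k,$$
of length $8k+4$, represents the identity.

Fix a vertex $T_0\in K(G)$ and, for each generator $s$, an edge path from $T_0$ to $sT_0$. Then $w_k$ determines a loop $c_k$. Each of the finitely many relators gives a loop that bounds in $K(G)$. Thus, with coefficients modulo two, $c_k=\partial\Sigma$ for a set $\Sigma$ of at most $C\cdot\mathrm{Area}(w_k)$ triangles, where $C$ is independent of $k$.

Let $\gamma_k$ be the path from $\varphi^{-k}T_0$ to $\varphi^kT_0$ labelled by $\varphi^{2k}$. The loop $c_k$ consists of the four translates
$$\gamma_k,\qquad\alpha_{u_+}\gamma_k,\qquad\alpha_{u_+}\beta_{u_-}\gamma_k,\qquad\beta_{u_-}\gamma_k \tag{9}$$
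and four connecting paths of bounded length. The four translates have the same image under $\rho$.

Choose an edge $e=[S,S']$ on the axis of $\varphi$ in $K(P)$. Call an edge of $K(G)$ *crossing* if $\rho$ maps it onto $e$. Define the *position* of a crossing edge to be $(x_4(T),x_5(T))\in S\times S$, where $T$ is its endpoint over $S$. Give $S\times S$ the maximum metric, and fix $o\in S$.

Since $\varphi$ is hyperbolic, the following hold for large $k$. The connecting paths contain no crossing edges. The crossing edges of $\gamma_k$ form a finite list independent of $k$. This list has odd length, because $e$ separates the endpoints of $\rho(\gamma_k)$.

By (8), the positions of the crossing edges in the four paths (9) lie within a fixed distance $r_0$ of, respectively,
$$(o,o),\qquad(u_+o,o),\qquad(u_+o,u_-o),\qquad(o,u_-o).$$
By Lemma 5.2, these points are pairwise at distance at least $c\lambda^k$, for constants $c>0$ and $\lambda>1$. So for large $k$, the crossing edges in the mod-two support of $c_k$ form four disjoint clusters, each of odd cardinality.

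A triangle containing a crossing edge contains exactly two. Their endpoints over $S$ are equal or adjacent, so their positions differ by at most one by Lemma 5.1.

Form a finite graph whose vertices are the crossing edges of triangles of $\Sigma$, with one edge for each such triangle. Since $\partial\Sigma=c_k$, its vertices of odd degree are exactly the members of the four clusters. Each component has an even number of vertices of odd degree, so some component meets two clusters. That component has at least $c\lambda^k-2r_0$ edges. Therefore
$$C\cdot\mathrm{Area}(w_k)\ge c\lambda^k-2r_0,$$
which is the required bound.

Finally, let $\Gamma\le\mathrm{Aut}(G)$ be as in the theorem, with $n\ge4$. Embed it in $\mathrm{Out}(G*\mathbb Z/2)$ by fixing the new factor, and let that factor play the role of $A_5$. The image contains $\varphi$ and $\alpha$. It also contains $\beta$, which is the image of $\iota_u$. The argument above applies. ∎

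## 6. The exponential upper bound

We prove Theorem C(2). Assume all $A_i$ are finite and $n\ge2$, the case $n=1$ being trivial. Fix a $G$-tree $T_0$ all of whose vertices have nontrivial stabilizer.

### Folding paths

A *morphism* of $G$-trees is an equivariant map sending each edge homeomorphically onto an edge. Given a morphism $T\to T_0$, a *fold* equivariantly identifies two distinct edges of $T$ that have a common endpoint and the same image.

These two edges lie in different orbits, since $T_0$ has trivial edge stabilizers. So the quotient $T'$ is a $G$-tree with one fewer edge orbit, and it inherits a morphism to $T_0$. A morphism to $T_0$ admitting no fold is injective, hence an isomorphism.

Folding only the initial halves of the two edges gives a $G$-tree $T^\circ$ that collapses onto both $T$ and $T'$. We associate to the fold the path $[T],[T^\circ],[T']$ in $K(G)$, ignoring constant steps. A maximal sequence of folds thus gives a *folding path* from $[T]$ to $[T_0]$.

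If we subdivide the target and pull the subdivision back, each fold becomes a sequence of partial folds. All the intermediate trees have class $[T^\circ]$, so the folding path is unchanged.

**Lemma 6.1.** There is a constant $C$ such that, if $T$ has $N$ edge orbits, any two folding paths for a morphism $T\to T_0$ together bound a disc of area at most $CN^2$.

*Proof.* Let $T_{ij}$ be the quotient of $T$ by the identifications made in the first $i$ folds of one sequence and the first $j$ folds of the other. Two edges about to be folded in either sequence have images in $T_{ij}$ that are equal or can be folded. Thus each of $T_{ij}\to T_{i+1,j}$ and $T_{ij}\to T_{i,j+1}$ is an isomorphism or a fold.

We obtain a grid of at most $N^2$ loops, each of length at most eight. Two sides of the grid are the given paths, and the other two are constant at $[T_0]$. Loops of length at most eight have bounded area, because $K(G)$ is simply connected, locally finite and cocompact. ∎

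### Outer automorphisms

Fix a finite symmetric generating set of $\mathrm{Out}(G)$. For each generator $s$, map $sT_0\to T_0$ by sending each vertex to the vertex with the same stabilizer and extending linearly. This is a morphism after subdividing each edge into at most $M$ pieces, for a constant $M$. Fix a folding path for each of these maps.

Suppose $s_1\cdots s_L=1$, and put $T_i=s_1\cdots s_iT_0$. Translates of the chosen paths form a loop in $K(G)$. Since the action is proper and cocompact, it suffices to bound the area of this loop exponentially in $L$.

Consider the composite of the translated maps,
$$f:T_0=T_L\to T_{L-1}\to\dots\to T_0.$$
It is a morphism on a subdivision of $T_L$ with $O(M^L)$ edge orbits. By the remark on subdivisions, our loop is a folding path for $f$.

The map $f$ also has a constant folding path. By equivariance, $f$ fixes every vertex of $T_0$. First perform only folds within the image of an individual original edge (and its translates), until each such image embeds in the target. Every intermediate tree, including the half-folded ones, is $T_0$ with each edge replaced by a finite tree attached at two distinct points. Its class is therefore $[T_0]$. At the end of this stage the core maps isomorphically onto $T_0$, and this remains true under all further folds and half folds.

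By Lemma 6.1, our loop has area $O(M^{2L})$. This proves the bound for $\mathrm{Out}(G)$.

### Automorphisms

Put $G'=G*\langle t\rangle$ with $t^2=1$, and embed $\mathrm{Aut}(G)$ in $\mathrm{Out}(G')$ by fixing $t$. For a vertex $T$ of $K(G')$, let $T_G$ be the convex hull of the vertices with nontrivial stabilizer in $G$. Let $x(T)\in T_G$ be the point nearest to the vertex fixed by $t$.

Attach to $T_G$ an edge from $x(T)$ to a new vertex fixed by $t$, and extend equivariantly to a $G'$-tree. Call its class $\pi(T)$. As in Lemma 5.1, a collapse of $T$ induces a collapse of the pointed tree $(T_G,x(T))$. So $\pi$ is simplicial, and by construction $\pi^2=\pi$.

The image $K'$ of $\pi$ is thus a simplicial retract of $K(G')$. It is simply connected, and its loops have no larger area in $K'$ than in $K(G')$.

The group $\mathrm{Aut}(G)$ preserves $K'$ and acts properly on it. The action is cocompact, because there are finitely many classes $[T_G]$ modulo $\mathrm{Out}(G)$, and inner automorphisms of $G$ move the marked point through its $G$-orbit. The bound for $\mathrm{Out}(G')$ therefore gives the bound for $\mathrm{Aut}(G)$. ∎

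## 7. Proofs of Theorems A and B

Theorem B follows from Theorem 4.1 and Theorem C.

CAT(0) groups have at most quadratic Dehn function, and Dehn functions are unchanged on passing to finite-index subgroups. So Theorem B shows that $\mathrm{Out}(W_n)$ and $\mathrm{Out}^0(W_n)$ are not CAT(0) for $n\ge5$, and that $\mathrm{Aut}(W_n)$ and $\mathrm{Aut}^0(W_n)$ are not CAT(0) for $n\ge4$. Theorem 3.2 covers $\mathrm{Out}(W_4)$ and $\mathrm{Out}^0(W_4)$.

Conversely, $\mathrm{Aut}(W_3)$ is CAT(0) by [PRW], and hence so is $\mathrm{Aut}^0(W_3)$. The remaining groups with $n\le3$ are finite or finitely generated and virtually free, so they act geometrically on trees. This proves Theorem A. ∎
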